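\documentclass[11pt,fleqn,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Preservers and Additive Spanners: Sparser in Small Steps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The size of many sparse subgraphs is governed by the number of long, essentially unique paths that fit in a graph. We prove that an acyclic system of such paths, with average degree $D$ and average length $L$, needs $DL^2\exp(2\sqrt{\ln D\ln L})$ vertices, up to a subpolynomial factor. For infinitely many ratios $\ln D/\ln L$, known lattice constructions attain this expression with $2\sqrt2$ in place of $2$.

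For directed graphs, it follows that reachability between $p=n^{2-\rho}$ pairs can be preserved with $p\cdot n^{\rho^2/4+o(1)}$ edges. The earlier exponents were linear in $\rho$, and the lower bound is about $\rho^2/8$ for small $\rho$. For undirected unweighted graphs we obtain polynomially smaller distance preservers. These give every graph a $+4$ spanner with $O(n^{1.39})$ edges, below the $n^{7/5}$ of Chechik [SODA 2013]. The same size suffices for additive error $10$ under an edge failure.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a graph on $n$ vertices, and let $d_G$ be its shortest-path distance. A subgraph $H$ is a \emph{$k$-spanner} if $d_H\le k\cdot d_G$, and a \emph{$+\beta$ spanner} if $d_H\le d_G+\beta$. It is \emph{fault-tolerant} if the guarantee continues to hold when a bounded set of vertices or edges is removed from both graphs.

For multiplicative stretch, the price of vertex faults is now understood. Dinitz and Krauthgamer~\cite{DK11b} converted any spanner construction into a fault-tolerant one with polynomial overhead, replacing the exponential overhead of~\cite{CLPR09}. Bodwin and Patel~\cite{BP19} later found the optimal overhead. The main constructions of sparse fault-tolerant \emph{additive} spanners also start from ordinary spanners~\cite{BCP12,BGGLP15}, but here even the fault-free problem is open. Undirected unweighted graphs have $+2$ spanners with $\tilde O(n^{3/2})$ edges~\cite{ACIM99} and $+6$ spanners with $O(n^{4/3})$ edges~\cite{BKMP10}, and no constant error allows an exponent below $4/3$~\cite{AB17}. For error $4$, Chechik's bound $\tilde O(n^{7/5})$~\cite{Che13} has been improved only in its logarithmic factors, most recently by Kadria and Lifshitz~\cite{KL26}.

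Behind this question is a more basic one. Given $p$ pairs of vertices, a \emph{distance preserver} is a subgraph that keeps their distances exactly. A \emph{reachability preserver} of a digraph keeps a path for each pair that has one.

For distances in undirected unweighted graphs, Bodwin and Vassilevska Williams~\cite{BV21} proved the bound $O((np)^{2/3}+np^{1/3})$. Recent work~\cite{CCTY26,Pre26} addresses the second term, which matters only for $p<n$. At $p=n$ the upper bound is $O(n^{4/3})$ and the lower bound is $\Omega(n^{6/5})$~\cite{CE06}. For reachability, Bodwin, Hoppenworth, and Trabelsi~\cite{BHT23} proved $O(n^{3/4}p^{1/2}+n^{5/8}p^{11/16}+n)$, and Bodwin and Le~\cite{BL24} refined their argument. The lower bound is $\Omega(n^{2/(j+1)}p^{(j-1)/j})$ for every positive integer $j$~\cite{CE06,AB18}. For $p=n^{2-\rho}$ and small $\rho$, these upper and lower bounds are $p\cdot n^{\Theta(\rho)}$ and $p\cdot n^{(1+o(1))\rho^2/8}$. So even the order of the exponent was unknown.

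\subsection{Results and Techniques}

\paragraph{Reachability.}
Our main result shows that the quadratic order is the right one, and gives a single bound for all $p\ge\sqrt n$.

\begin{theorem}\label{thm:reach}
Fix $0<\rho\le 3/2$. Any $p=n^{2-\rho}$ pairs in an $n$-vertex digraph have a reachability preserver with $p\cdot n^{\lambda(\rho)+o(1)}$ edges, where
\[
 \lambda(\rho)=\frac{\rho^2}{2+\rho+2\sqrt{1+\rho-\rho^2}}\le\frac{\rho^2}{4}.
\]
\end{theorem}

For example, $n^{3/2}$ pairs need at most $O(n^{1.553})$ edges. The lower bound there is $\Omega(n^{1.535})$, and the bound of~\cite{BHT23} is about $n^{1.656}$.

\paragraph{Distances and additive error.}
The extremal theorem behind Theorem~\ref{thm:reach} also applies to shortest paths.

\begin{theorem}\label{thm:dist}
In an undirected unweighted graph, any $n$ pairs have a distance preserver with $O(n^{1.275})$ edges, and any $n^{1.22+o(1)}$ pairs have one with $O(n^{1.39})$ edges.
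\end{theorem}

\begin{theorem}\label{thm:spanner}
Every undirected unweighted graph has a $+4$ spanner with $O(n^{1.39})$ edges. It also has a $+10$ spanner with $O(n^{1.39})$ edges that tolerates any one edge failure. Both can be found in polynomial time.
\end{theorem}

The second statement improves the $\tilde O(n^{7/5})$ bound of Bil\`o et al.~\cite{BGGLP15}, and uses their transformation. We do not prove that any of these exponents is optimal.

\paragraph{Small density increments.}
We work with a system of chains in a poset, and take a system that violates the desired inequality by the largest possible factor. Every small piece of it then obeys the inequality with the same factor. This forces even a slight forward move from a chain to sweep out a large interval. We sample pivots in these intervals and group the chains by pivot. One group has fewer elements and smaller degree, while its chains are about as long as before. If the move is small enough, this group is a worse violation, which is a contradiction. The small size of the step is what gives the constant $2$.

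Several ingredients are borrowed. Telescoping ancestor counts along a path is in the spirit of~\cite{AB18,BV21}, and passing to a subsystem near a path is the main idea of~\cite{BHT23}. Chen et al.~\cite{CCTY26} use preserver bounds to force the growth of balls. Sampling vertices to hit unions of near-shortest paths is standard for directed spanners (see~\cite{DK11a}), and labeling by a random first ancestor goes back to Cohen~\cite{Coh97}. The new parts are the extremal argument of Section~\ref{sec:step} and the treatment of shared edges in Section~\ref{sec:dist}.

\section{Chain Systems}

We write $f\lesssim g$ for $f\le n^{o(1)}g$, and $f\approx g$ if also $g\lesssim f$. Two standard facts are used repeatedly.
\begin{itemize}
\item[(H)] Polynomially many subsets of an $N$-element set, each of size at least $k$, are all met by some set of $O((N/k)\log n)$ elements.
\item[(R)] Order $N$ elements at random. Along a nested sequence of nonempty subsets, the first element of the subset changes at most $\ln N$ times in expectation.
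\end{itemize}
In a poset, let $A(x)=\{y:y\le x\}$ and $[y,x]=\{z:y\le z\le x\}$.

\begin{definition}
A \emph{chain system} is a finite poset $V$ with a family of nonempty chains such that, for every $x\in V$, the sets
\[
 \{z:\min P\le z<x\},\qquad P\ni x,
\]
are pairwise disjoint. An \emph{incidence} is a pair $(P,x)$ with $x\in P$. If there are $N$ elements, $p$ chains and $E$ incidences, the \emph{degree} is $D=E/N$ and the \emph{length} is $L=E/p$.
\end{definition}

The property survives deleting elements or incidences, cutting chains into disjoint subchains, and weakening the order so long as the chains remain chains. Also, if a system is a disjoint union of parts, then some part has degree at least $D/2$ and length at least $L/2$. Indeed, the quantity $E-DN/2-Lp/2$ is additive over the parts and sums to zero.

\begin{theorem}\label{thm:chain}
For every $\varepsilon>0$, every chain system with $D,L\ge4$ satisfies
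\[
 DL^2\exp\big(2\sqrt{\ln D\ln L}\big)=O_\varepsilon(N^{1+\varepsilon}).
\]
\end{theorem}

\subsection{Two Basic Bounds}

\begin{lemma}\label{lem:base}
If $D,L\ge4$ then $DL^2\le32N$.
\end{lemma}
\begin{proof}
Call $(P,x)$ \emph{late} if at least $L/4$ elements of $P$ precede $x$. At least $E/2$ incidences are late. Let $d_x$ be the number of late incidences at $x$.

Take a late $(P,x)$, and let $x'$ be the predecessor of $x$ in $P$. Consider the elements preceding $x$ on the other chains that are late at $x$. By the definition of a chain system they are distinct, and none is in $A(x')$. Thus $|A(x)|-|A(x')|\ge(d_x-1)L/4$. The left side sums to at most $N$ along each chain, so by convexity
\[
 pN\ge\frac L4\sum_x d_x(d_x-1)\ge\frac L4\cdot\frac E2\cdot\frac D4 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:local}
If every interval has at most $T$ elements, then there is a chain system on at most $\min\{T,N\}$ elements with degree at least $D/2$ and length at least $L/(2+4\ln N)$.
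\end{lemma}
\begin{proof}
Order $V$ at random. Label $x$ by the first element of $A(x)$ and the first element of $\{z:z\ge x\}$. Each label class lies in an interval. By (R), some order cuts the chains into at most $(1+2\ln N)p$ pieces in total. Now average over the classes.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:chain}}\label{sec:step}

Fix $0<\alpha<1$ and put $F(D,L)=DL^2\exp(2\alpha\sqrt{\ln D\ln L})$. Let $R=R(n)$ be the maximum of $F(D,L)/N$ over chain systems with $N\le n$ and $D,L\ge4$. We show that $R\le n^{o(1)}$. Since $D,L\le2N$ by Lemma~\ref{lem:base}, the theorem then follows by taking $\alpha$ close to $1$.

Suppose instead that $R\ge n^{\Omega(1)}$ for infinitely many $n$. For each such $n$ take a maximizing system, so that $N=F(D,L)/R$. We pass to subsequences whenever we need an exponent to converge or a bounded parameter to be constant. Write $D\approx n^\delta$ and $L\approx n^\lambda$. Lemma~\ref{lem:base} gives $\delta,\lambda>0$. Maximality gives the following, for all $D',L'\ge n^{\Omega(1)}$:
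\begin{equation}\label{eq:ext}
\begin{minipage}{0.85\textwidth}
a chain system on at most $n$ elements, with degree $\gtrsim D'$ and length $\gtrsim L'$, has $\gtrsim F(D',L')/R$ elements.
\end{minipage}
\end{equation}
Let $M$ be a large constant, depending on $\alpha,\delta,\lambda$, with $1/M\le\min\{\delta,\lambda\}/2$. Put $\xi=M^{-2}$ and $q=\lceil n^\xi\rceil$. The constants in $O(\xi)$, $O(M^{-2})$ and $\Theta(1/M)$ below do not depend on $M$.

\paragraph{Step 1: slabs.}
For $0\le i\le M$ put $\Delta_i=N/q^i$. The $q^i$ \emph{slabs of level $i$} are the classes of $V$ by the value of $\lceil |A(x)|/\Delta_i\rceil$. Each level refines the previous one. If $y\le z$ lie in one slab of level $i$, then so does $[y,z]$, and $|A(z)\setminus A(y)|<\Delta_i$.

The \emph{type} of $(P,x)$ is the vector of powers of two $(h_0,\dots,h_M)$ such that the level-$i$ slab of $x$ contains at least $h_i$ and fewer than $2h_i$ elements of $P$. Keep only the incidences of the most common type, and let $E'\approx E$ be their number. Each chain now has fewer than $2h_i$ elements in each level-$i$ slab, and at most $E/h_i$ pairs of a chain and a level-$i$ slab intersect. Hence $E'\le2h_iq^ip$ and $E'\le 2h_{i+1}qE/h_i$. This gives
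\begin{equation}\label{eq:h}
 h_i\gtrsim L/q^i,\qquad h_{i+1}\le h_i\lesssim q\,h_{i+1}.
\end{equation}
Define the thresholds $t_i=F(D,h_i)/(qR)$.

\begin{claim}\label{clm:sparse}
Let $X\subseteq V$ satisfy $|[y,z]\cap X|\le2t_i$ for all $y,z\in X$ that share a slab of level $i$. Then $X$ carries $o(E')$ of the kept incidences.
\end{claim}
\begin{proof}
Otherwise restrict to $X$, cut the chains at the level-$i$ slabs, and make different slabs incomparable. This system has degree $\gtrsim D$ and length $\gtrsim h_i\gtrsim n^{\lambda/2}$. Lemma~\ref{lem:local} and~\eqref{eq:ext} give $2t_i\gtrsim F(D,h_i)/R=qt_i$, which is false.
\end{proof}

\paragraph{Step 2: cleaning.}
Put $V_0=V$. For $z\in V_i$, let $K_i(z)$ be the set of $y\in V_i$ with $y\le z$ that lie in the level-$i$ slab of $z$. Put
\[
 V_{i+1}=\{z\in V_i:|K_i(z)|\ge2t_i\}\qquad(0\le i<M).
\]
Call $x\in V_M$ \emph{anchored} if its level-$M$ slab contains an element $\tau(x)$ with $|[x,\tau(x)]\cap V_M|>t_M$. Claim~\ref{clm:sparse} applies to each $V_i\setminus V_{i+1}$ and to the unanchored part of $V_M$. So all but $o(E')$ kept incidences are at anchored elements.

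By the definition of a chain system, each $x$ has at most $2q^M$ incidences with $|[\min P,x]|>\Delta_M$. These total $o(E')$, since $q^M\lesssim D^{1/2}$. Discard them, together with the incidences at elements that are not anchored.

Let $s=\lfloor E'/(4(M+1)p)\rfloor\approx L$. Cut the remaining chains into chains of exactly $(M+1)s$ elements, dropping the remainders. At least $E'/4$ incidences survive. On such a chain $P$, let $u_i=u_i(P)$ be the element in position $is+1$. For each $x\in P$,
\begin{equation}\label{eq:small}
 |[u_0,\tau(x)]|\le|[u_0,x]|+|A(\tau(x))\setminus A(x)|\le2\Delta_M .
\end{equation}

\paragraph{Step 3: the critical level.}
A slab $\Sigma$ of level $i$ is \emph{fat for $P$} if
\[
 |[u_i,\tau(x)]\cap V_i\cap\Sigma|>t_i\quad\text{for some }x\in P.
\]
It is \emph{maximal} if, in addition, no slab of smaller level containing it is fat for $P$. Let $b_i$ be the number of maximal fat slabs of level $i$.

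The last $s$ elements of $P$ are anchored and are $\ge u_M$, so they lie in fat slabs of level $M$. Thus $\sum_i2h_ib_i\ge s$. Let $j$ be the least level with $h_jb_j\ge s/\ln^2n$. Keep only the chains with the most common value of $j$, and write
\[
 h_j\approx Ln^{-\theta},\qquad q^j\approx n^{\theta+\chi},\qquad
 \psi=2\alpha\sqrt\delta\,\big(\sqrt\lambda-\sqrt{\lambda-\theta}\big).
\]
By~\eqref{eq:h}, $\chi\ge0$ and $\theta\le1/M$. By the definition of $F$,
\begin{equation}\label{eq:t}
 t_j\approx Nn^{-2\theta-\psi-\xi}.
\end{equation}
Some slab of level $j$ is fat, so~\eqref{eq:small} gives $t_j<2\Delta_M$. This says that $2\theta+\psi\ge(M-1)\xi$. Therefore $\theta=\Theta(1/M)$, and in particular $j\ge1$. Put $i=j-1$. By~\eqref{eq:h}, $t_i\lesssim n^{O(\xi)}t_j$.

\paragraph{Step 4: pivots.}
For each maximal fat slab $\Sigma$ of level $j$, take a set $[u_j,\tau(x)]\cap V_j\cap\Sigma$ that witnesses its fatness. Let $Z_P$ be the union of these sets. Then
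\[
 |Z_P|\ge b_jt_j\gtrsim Nn^{-\theta-\psi-\xi}.
\]
By (H), some set $Z$ with $|Z|\lesssim n^{\theta+\psi+\xi}$ meets every $Z_P$. Give each $P$ a \emph{pivot} in $Z\cap Z_P$. Let $P^*$ consist of the $s$ elements of $P$ from $u_i$ up to, but excluding, $u_j$. For $z\in Z$, let $W_z$ be the union of the chains $P^*$ with pivot $z$.

We claim that $|W_z|\le2\Delta_i$. Take $u\in P^*$, where $P$ has pivot $z$. Then $u_i\le u\le z\le\tau(x)$ for some $x\in P$. By maximality, the level-$i$ slab of $z$ is not fat for $P$. So at most $t_i$ elements of $K_i(z)$ are above $u$. But $z\in V_{i+1}$, so $|K_i(z)|\ge2t_i$. Hence $u\in A(z)\setminus A(y)$ for at least half of the elements $y\in K_i(z)$. Each of these differences has fewer than $\Delta_i$ elements, and double counting proves the claim.

Form the disjoint union of the posets $W_z$, with each chain $P^*$ placed in the copy of its pivot. This system has $\approx E$ incidences and at most $2|Z|\Delta_i\lesssim Nn^{\psi-\chi+2\xi}$ elements. Its degree is therefore
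\begin{equation}\label{eq:newdeg}
 \gtrsim Dn^{\chi-\psi-2\xi}.
\end{equation}

\paragraph{Step 5: cells.}
Order each $W_z$ at random and label $y\in W_z$ by the first element of $W_z\cap A(y)$. Call the label classes \emph{cells}. By (R), we can fix the orders so that a chain is cut into at most $1+\ln n$ pieces on average.

The cell with label $u$ lies in $[u,z]$. Choose a chain $Q$ with pivot $z$ and $u\in Q^*$. Delete from the cell all elements in slabs of level at most $i$ that are fat for $Q$. By the choice of $j$, each piece of a chain loses at most
\[
 \sum_{k\le i}2h_kb_k(Q)\le 2Ms/\ln^2n
\]
elements. So only an $o(1)$ fraction of all incidences is lost.

The cell lies in $[u_i(Q),\tau(x)]\cap V_i$ for some $x\in Q$. After the deletion it therefore has at most $t_i$ elements in each slab of level $i$. By~\eqref{eq:t}, its size is at most
\[
 q^it_i\lesssim Nn^{\chi-\theta-\psi+O(\xi)}.
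\]
By averaging, some cell has length $\gtrsim L$ and degree as in~\eqref{eq:newdeg}. Apply~\eqref{eq:ext} to this cell, and recall that $N=F(D,L)/R$. Comparing exponents gives
\[
 \chi-\theta-\psi+O(\xi)\ \ge\ \chi-\psi-2\xi
 +2\alpha\sqrt\lambda\,\big(\sqrt{\delta+\chi-\psi-2\xi}-\sqrt\delta\big).
\]
Now use $\chi\ge0$ and $\psi=\alpha\theta\sqrt{\delta/\lambda}+O(M^{-2})$. We obtain
\[
 \theta\le\alpha^2\theta+O(M^{-2}).
\]
Since $\alpha<1$ and $\theta=\Theta(1/M)$, this is false for large $M$. \qed

\medskip
We will use the theorem in the following form, for constants $x,y>0$:
\begin{equation}\label{eq:use}
 D\gtrsim n^x\text{ and }L\gtrsim n^y\quad\Longrightarrow\quad N\gtrsim D\,n^{2y+2\sqrt{xy}},
\end{equation}
whenever $N\le n^{O(1)}$.

\subsection{Reachability Preservers}

\begin{proof}[Proof of Theorem~\ref{thm:reach}]
An in-tree and an out-tree preserve each strongly connected component, using at most $2n$ edges in total. Contract the components, and let $H$ be an edge-minimal preserver of the resulting acyclic graph. Order its vertices by reachability. Every edge of $H$ lies on all paths of some demand pair; assign it to one such pair. For each pair, the heads of its assigned edges form a chain.

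Suppose that $x$ is the head of an edge $e$ assigned to the chain $P$, and that $\min P\le z<x$. Any path from $z$ to $x$ extends to a path for the demand pair, so it ends with $e$. Different chains enter $x$ by different edges, so this is a chain system. It has $|E(H)|$ incidences, at most $n$ elements and at most $p$ chains.

If $|E(H)|\ge pn^{y}$, the length is at least $n^y$ and the degree is at least $n^x$, where $x=1+y-\rho$. When $x,y>0$, \eqref{eq:use} forces $x+2y+2\sqrt{xy}\le1$. The left side increases with $y$. Equality amounts to $5y^2-(2\rho+4)y+\rho^2=0$ and $3y\le\rho$, which holds at $y=\lambda(\rho)$. Finally, the denominator in $\lambda(\rho)$ is concave and is at least $4$ at both ends of $[0,3/2]$.
\end{proof}

\section{Distance Preservers}\label{sec:dist}

Shortest paths become chains once we record, along with each vertex, how much length has been used so far. This multiplies the number of elements by the length of the paths. The difficulty is that a path may be far longer than the number of edges for which it is responsible. We handle it by bundling nearby paths and, when those edges are far apart, by sampling vertices.

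\begin{proposition}\label{prop:dist}
Let $\delta>0$ and $0<\mu<\lambda$, and put $b=2\delta+\lambda-1+2\sqrt{\delta\mu}$. Suppose that some $0<g_0<b$ satisfies
\begin{align}
 2\lambda+2\sqrt{\lambda(b-g_0)}&>1-\delta+\mu+g_0,\label{eq:A}\\
 2(\lambda-\mu)+2\sqrt{(\lambda-\mu)b}&>1-\delta-g_0.\label{eq:B}
\end{align}
If $p\lesssim n^{1+\delta-\lambda}$ and $n$ is large, then every edge-minimal distance preserver of $p$ pairs in an undirected unweighted graph has at most $n^{1+\delta}$ edges.
\end{proposition}

Theorem~\ref{thm:dist} follows from these two choices.
\[
\begin{array}{cccc|c|c|c}
 \delta&\lambda&\mu&g_0&b&\eqref{eq:A}&\eqref{eq:B}\\\hline
 0.275&0.275&0.08&0.034&0.1216\ldots&0.860\ldots>0.839&0.698\ldots>0.691\\
 0.39&0.17&0.045&0.034&0.2149\ldots&0.690\ldots>0.689&0.577\ldots>0.576
\end{array}
\]

In the rest of this section, suppose that minimal preservers with more than $n^{1+\delta}$ edges exist for infinitely many $n$. All distances $d(\cdot,\cdot)$ are measured in the preserver. Fix a sufficiently small constant $\eta>0$, and put $m=\lfloor n^\mu\rfloor$.

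\subsection{From Shortest Paths to Chains}

A \emph{geodesic} is an oriented shortest path. Let
\[
 I_a(u,v)=\{z:d(u,z)+d(z,v)\le d(u,v)+a\}.
\]
For a geodesic $Q$ from $u$ to $v$, write $I_a(Q)=I_a(u,v)$.

\begin{lemma}\label{lem:lift}
Let $X$ be a set of vertices, $a\ge1$ an integer, and $\phi$ an integer function with $|\phi(x)-\phi(y)|\le d(x,y)$. Consider a family of sequences in $X$, each listed in order along a geodesic. Suppose that
\begin{enumerate}
\item[(i)] a sequence from $u$ to $v$ has $d(u,v)-\phi(v)+\phi(u)\le a$;
\item[(ii)] if $x$ occurs in two sequences, starting at $u$ and $u'$, then $X\cap I_0(u,x)\cap I_0(u',x)=\{x\}$.
\end{enumerate}
Then there is a chain system on $2a|X|$ elements with $a$ chains for each sequence, each as long as that sequence.
\end{lemma}
\begin{proof}
Put $\tilde d(x,y)=d(x,y)-\phi(y)+\phi(x)\ge0$. On $X\times\{0,\dots,2a-1\}$, let $(x,k)\le(y,k')$ if $k'-k\ge\tilde d(x,y)$. This is a partial order. A sequence starting at $u$ gives $a$ disjoint chains, consisting of the elements $(x,k+\tilde d(u,x))$ for a fixed $0\le k<a$. Suppose that an element $(z,k')$ is above the first element of such a chain and strictly below its element over $x$. Then $\tilde d(u,z)+\tilde d(z,x)\le\tilde d(u,x)$, so $z\in I_0(u,x)$, and also $z\ne x$. Now (ii) gives the required disjointness.
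\end{proof}

An edge $e$ with head $x$, on a geodesic starting at $s$, is \emph{forced} if every shortest $s$--$x$ path uses $e$. If $u$ precedes $x$ on this geodesic and $z\in I_0(u,x)\setminus\{x\}$, then every shortest $z$--$x$ path ends with $e$. Consequently, \emph{sequences of heads of forced edges satisfy (ii), provided that no edge is used twice}.

\subsection{Choosing a Scale}

For a power of two $c\ge1$, put
\[
 r(c)=c\lceil1+\log_2n\rceil,\qquad \Gamma(c)=n^{\delta+2\mu+2\sqrt{\delta\mu}-\eta}/c .
\]
For each edge $e$, let $c(e)$ be the least $c$ such that at least $\Gamma(c)$ vertices are within distance $r(c)$ of an endpoint of $e$. There are $O(\log n)$ possible values. Fix the most common value $c$, and call the edges with $c(e)=c$ \emph{candidates}. Passing to a subsequence, write $c\approx n^{\mu+g}$.

\begin{lemma}\label{lem:marks}
There is a set of $\gtrsim n^{1+\delta}$ candidates, called \emph{marks}, such that every geodesic of length at most $c/2$ has fewer than $m$ marks among its forced edges.
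\end{lemma}
\begin{proof}
This is trivial if $c=1$. Otherwise, while some geodesic of length at most $c/2$ has $m$ remaining candidates as forced edges, remove these $m$ edges and record the sequence of their heads. It suffices to show that fewer than half of the candidates are removed.

Suppose not, so that $E_1\gtrsim n^{1+\delta}$ edges are removed. Repeatedly delete a vertex occurring in fewer than $E_1/(4n)$ sequences, or a sequence with fewer than $m/4$ vertices. At most $E_1/2$ occurrences are lost, so some vertex $v$ survives.

Put $X_0=\{v\}$, and let $X_{k+1}$ be the union of the surviving sequences that meet $X_k$. For some $k\le\log_2n$ we have $|X_{k+1}|\le2|X_k|$. Apply Lemma~\ref{lem:lift} to the sequences meeting $X_k$, with $X=X_{k+1}$, $\phi=0$ and $a=c/2$. The resulting system has degree $\gtrsim n^\delta$ and length $\gtrsim n^\mu$. By~\eqref{eq:use}, $c|X|\gtrsim n^{\delta+2\mu+2\sqrt{\delta\mu}}$, so $|X|\ge\Gamma(c/2)$.

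But $X$ is within distance $r(c/2)$ of $v$, which is an endpoint of a candidate $e$. This contradicts the minimality of $c(e)$.
\end{proof}

Since the preserver is minimal, each mark lies on every shortest path of some demand pair. Assign it to one such pair, and fix a geodesic for each pair. Cut these geodesics into pieces with exactly $\ell$ assigned marks, dropping the remainders. The bound on $p$ lets us choose $\ell\approx n^\lambda$ so that half of the marks survive.

We get $\gtrsim n^{1+\delta}/\ell$ geodesics, called \emph{routes}. Each route \emph{owns} $\ell$ marks, which lie on every shortest path between its ends, and no mark has two owners. Divide each route into consecutive \emph{blocks} with $2m$ owned marks each, again dropping the remainder. By Lemma~\ref{lem:marks}, each block is longer than $c/2$, and the first marks of consecutive blocks are more than $c/2$ steps apart.

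\subsection{Bundling the Routes}

Put $T=\lceil1/\eta\rceil$. For each route, start with $Q$ equal to the route and $a=2\cdot4^{T+1}r(c)$. Split $Q$ into three parts with equally many blocks, up to rounding. If the first or last part $Q'$ has $|I_{a/4}(Q')|<n^{-\eta}|I_a(Q)|$, replace $(Q,a)$ by $(Q',a/4)$ and repeat.

There are at most $T$ replacements. At the end $8r(c)\le a\lesssim c$, and each of the three parts has $\gtrsim\ell/m$ blocks. Keep the routes with the most common pair $(a,t)$, where $t$ is the power of two with $t\le|I_a(Q)|<2t$.

The ball of radius $r(c)$ around the first mark of a block of $Q$ has at least $\Gamma(c)$ vertices and lies in $I_a(Q)$. These marks are spaced along a geodesic, so each vertex is in $O(\log n)$ of the balls. Thus $t\gtrsim\Gamma(c)\ell/m$. Define
\begin{equation}\label{eq:D1}
 D_1=t\,n^{\delta-1-2\eta}\gtrsim n^{b-g-3\eta}.
\end{equation}

Let $u_0,u_1,u_2,u_3$ be the division points of $Q$. By (H), a set of $\lesssim n^{1+\eta}/t$ vertices contains, for each route, some $z_1\in I_{a/4}(u_0,u_1)$ and some $z_2\in I_{a/4}(u_2,u_3)$. The walk through $u_0,z_1,u_1,u_2,z_2,u_3$ has length at most $d(u_0,u_3)+a/2$. Hence
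\begin{align*}
 d(z_1,u_1)+d(u_1,u_2)+d(u_2,z_2)&\le d(z_1,z_2)+a/2,\\
 d(u_0,z_1)+d(z_1,z_2)+d(z_2,u_3)&\le d(u_0,u_3)+a/2 .
\end{align*}
Put $X=I_{a/2}(z_1,z_2)$ and $\phi=d(z_1,\cdot)$. The first inequality shows that $I_0(u_1,u_2)\subseteq X$, and that every sequence along a geodesic from $u_1$ to $u_2$ satisfies (i). The second shows that $X\subseteq I_a(Q)$, so $|X|<2t$.

Keep only the middle parts of the routes with the most common pair $(z_1,z_2)$. Their number $p_1$ satisfies
\begin{equation}\label{eq:p1}
 p_1\gtrsim\frac{n^{1+\delta}}{\ell}\cdot\frac{t^2}{n^{2+2\eta}}=\frac{tD_1}{\ell}.
\end{equation}

\subsection{Completing the Proof}

\paragraph{Short blocks: $g\le g_0$.}
Apply Lemma~\ref{lem:lift} to the heads of the owned marks in the middle parts. The system has $\lesssim tc$ elements and length $\gtrsim n^\lambda$. By~\eqref{eq:p1}, its degree is $\gtrsim D_1$. So~\eqref{eq:use} and~\eqref{eq:D1} give
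\[
 1-\delta+2\eta+\mu+g_0\ge2\lambda+2\sqrt{\lambda(b-g_0-3\eta)} .
\]
For small $\eta$ this contradicts~\eqref{eq:A}.

\paragraph{Long blocks: $g>g_0$.}
Pair up consecutive blocks in each middle part. Consider an owned mark $e$ in the first block of a pair. Let $y$ be its head, and let $w$ be the vertex $c/4$ steps after $y$ on the route. Then $w$ comes before the end of the second block, and $I_0(y,w)\subseteq X$ has more than $c/4$ vertices. By (H), fix $Y\subseteq X$ with $|Y|\lesssim t/c$ that meets all these sets. The \emph{portal} of $e$ is a fixed vertex of $Y\cap I_0(y,w)$ closest to $y$.

From the first block of each pair, \emph{select} one of its $2m$ owned marks uniformly and independently. For each route, the portals of its selected marks are distinct and lie in order on a geodesic from $u_1$ to $u_2$.

Delete the portal $x$ of a selected mark with head $y$ from its sequence if a mark selected by another route lies on every shortest $y$--$x$ path. Since $d(y,x)\le c/4$, Lemma~\ref{lem:marks} leaves fewer than $m$ such marks. Each is selected with probability at most $1/(2m)$, independently of this route's choices. So we can fix the selection so that at least half of the portal occurrences remain.

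We check (ii) for these sequences, with $Y$ in place of $X$. Let $x$ be the portal of $e$ in a sequence starting at $u$, and let $z\in Y\cap I_0(u,x)$ with $z\ne x$. Any shortest path through $u,z,x$ extends to a shortest path between the ends of the route. It therefore uses $e$, between $u$ and $x$. If $e$ came before $z$, then $z$ would be a vertex of $Y\cap I_0(y,w)$ closer to $y$ than $x$ is. Hence every shortest $z$--$x$ path uses $e$.

If (ii) failed, every shortest $z$--$x$ path would thus use two marks $e,e'$, selected by different routes and both with portal $x$. Say that $e$ comes first. Then $e'$ lies on every shortest path from the head of $e$ to $x$. So $x$ was deleted from the sequence of $e$, a contradiction.

Lemma~\ref{lem:lift} now gives a system with $2a|Y|\lesssim t$ elements and length $\gtrsim\ell/m$. By~\eqref{eq:p1} and~\eqref{eq:D1}, its degree is $\gtrsim D_1c/m\gtrsim n^{b-3\eta}$. Then~\eqref{eq:use} gives
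\[
 1-\delta+2\eta\ge g+2(\lambda-\mu)+2\sqrt{(\lambda-\mu)(b-3\eta)} .
\]
For small $\eta$ this contradicts~\eqref{eq:B}, which proves Proposition~\ref{prop:dist}. \qed

\section{Additive Spanners}

The passage from preservers to spanners is the usual clustering argument.

\begin{proof}[Proof of Theorem~\ref{thm:spanner}]
Greedily choose a set $S$ of $O(n^{0.61}\log n)$ vertices that contains a neighbor of every vertex of degree at least $n^{0.39}$. A vertex is \emph{clustered} if it is in $S$ or adjacent to $S$. Its \emph{center} is itself in the first case, and a fixed neighbor in $S$ in the second.

Let $H$ contain all edges at unclustered vertices, the edge from each other clustered vertex to its center, and an edge-minimal distance preserver of $S\times S$. A minimal preserver is found by deleting edges one at a time. By Proposition~\ref{prop:dist}, $H$ has $O(n^{1.39})$ edges.

Take a shortest $u$--$v$ path in $G$. If it has no clustered vertex, it lies in $H$. Otherwise let $u',v'$ be its first and last clustered vertices. In $H$, follow the path to $u'$, move to the center of $u'$, take a shortest path to the center of $v'$, move to $v'$, and follow the path to $v$. The centers are at distance at most $d_G(u',v')+2$, so this walk has length at most $d_G(u,v)+4$.

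For fault tolerance we use the following theorem of Bil\`o et al.~\cite{BGGLP15}. Let $H$ be a $+\beta$ spanner with a clustering $\mathcal C$, containing all edges at unclustered vertices and all edges to centers. Suppose that for every $u$ and every clustered $v$, the graph $H$ has a $u$--$v$ path whose excess over $d_G(u,v)$ is one of the following:
\begin{itemize}
\item at most $\beta-2$;
\item $\beta-1$, where $v$ is a center or the last edge comes from the center of $v$;
\item $\beta$, where $v$ is not a center and the last edge comes from the center of $v$.
\end{itemize}
Then adding to $H$ a $k$-spanner that tolerates one edge failure, and $O(n+|\mathcal C|^2)$ further edges, gives additive error $2\beta+\max\{2,k-3\}$ under one edge failure.

When $v$ is clustered we have $v'=v$, so our walk has one of these forms with $\beta=4$. If it is not a path, removing a closed subwalk lowers its excess to at most $2$. Take $k=5$, for which $O(n^{4/3})$ edges suffice~\cite{CLPR09}. The error is $10$ and the size is $O(n^{1.39})$.
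\end{proof}

\section{Conclusions and Future Work}

We proved an extremal bound for systems of unique paths that has the same form as the lattice constructions. It gives sparser reachability preservers, distance preservers and additive spanners. The main open question is the constant in front of $\sqrt{\ln D\ln L}$, which we have only placed between $2$ and $2\sqrt2$.

A second loss comes from shared edges. When the demand pairs have unique and edge-disjoint shortest paths, Lemma~\ref{lem:lift} with $\phi=0$, applied to pieces of equal length, gives the bound $n^{1+(\log_np)^2/4+o(1)}$ directly. Proving this for all inputs would lower the exponent of $+4$ spanners to $1.382$. Finally, it would be interesting to know whether error $4$ can be kept under a failure with fewer than $n^{7/5}$ edges.

\end{document}
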